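\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bN}{\mathbf N}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title[Embedded free boundary CMC disks]{Existence of embedded constant mean curvature disks with free boundary on convex surfaces in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
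Let $\Sigma$ be a smooth closed convex surface in $\RR^3$. For every $H$ with $0<H\le 1/\diam\Sigma$, we construct an embedded disk of constant mean curvature $H$ that meets $\Sigma$ orthogonally along its boundary and otherwise lies outside $\Sigma$. The min-max disks of Struwe and Cheng are only known to be branched immersions. We also exhibit a strictly convex body that contains a strictly stable free boundary annulus of constant mean curvature. Hence neither stability nor Morse index one forces a free boundary surface in a strictly convex body to be a disk.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement}
Let $K\subset\RR^3$ be a compact convex set with non-empty interior and smooth boundary $\Sigma$, and let $\bN$ be the outward unit normal of $\Sigma$. Write $\bB$ for the open unit disk. A free boundary disk of constant mean curvature (CMC) $H$ is a non-constant, weakly conformal map $u:(\overline\bB,\partial\bB)\to(\RR^3,\Sigma)$ such that
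\begin{equation}\label{eq:bvp}
\Delta u=H\,u_{x^1}\times u_{x^2}\ \text{ in }\bB,\qquad u_r\perp T_u\Sigma\ \text{ on }\partial\bB .
\end{equation}
Here $H$ is the sum of the principal curvatures.

Struwe \cite{St88} solved \eqref{eq:bvp} for almost every $H<2/R$, where $R$ is the radius of a ball containing $\Sigma$. Cheng added a Morse index bound \cite{Ch22} and treated other contact angles \cite{Ch23}. Their solutions may have branch points and self-intersections. A liquid surface has neither, so one would like to know whether \eqref{eq:bvp} has embedded solutions. We prove that it does, for all convex surfaces and on an explicit interval of values of $H$.

\begin{thm}\label{thm:main}
For every $H$ with $0<H\le 1/\diam K$ there is a smooth embedding $u:\overline\bB\to\RR^3$ which is conformal, solves \eqref{eq:bvp}, and satisfies
\[
u(\partial\bB)\subset\Sigma,\qquad u(\bB)\cap K=\emptyset .
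\]
The bounded region $W\subset\RR^3\setminus K$ cut off by this disk satisfies
$\operatorname{Area}(u)-H|W|<\frac{16\pi}{3H^2}$.
\end{thm}

The region $W$ is a drop resting on $K$ with contact angle $\frac\pi2$. No bound on the curvature or on the aspect ratio of $K$ is assumed.

If $\Sigma$ is strictly convex and $H$ is below its least mean curvature, then \cite[Theorem 1.2]{Ch22} gives a branched solution inside $K$. We therefore obtain a free boundary counterpart of Rellich's conjecture on the existence of a small and a large solution.

\begin{coro}
If $\Sigma$ is strictly convex, $0<H<\min H_\Sigma$ and $H\le1/\diam K$, then \eqref{eq:bvp} has two geometrically distinct non-constant solutions, one of which is embedded.
\end{coro}

\begin{rmk}
Theorem~\ref{thm:main} falls short of a complete answer in three respects. It concerns only the contact angle $\frac\pi2$. Its range of $H$ is between a quarter and a third of Struwe's. Finally, the disk lies outside $K$, and we do not decide whether an embedded disk always exists inside.
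\end{rmk}

A natural way to look for a disk inside $K$ is to take a surface that is embedded by construction and has index one, and to deduce its topology from the index. Our second result shows that this cannot work in general. Recall that a free boundary CMC surface $M\subset K$, with unit normal $\nu$ and second fundamental form $A$, has index form
\begin{equation}\label{eq:I}
I(\varphi)=\int_M\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)-\int_{\partial M}h^\Sigma(\nu,\nu)\varphi^2 ,
\end{equation}
where $h^\Sigma\ge0$ is the second fundamental form of $\Sigma$. We call $M$ \emph{strictly stable} if $I(\varphi)>0$ for all $\varphi\ne0$ with $\int_M\varphi=0$.

\begin{thm}\label{thm:annulus}
There is a smooth compact convex body in $\RR^3$, whose boundary has positive Gauss curvature, that contains a properly embedded, strictly stable free boundary CMC annulus. This annulus has Morse index one.
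\end{thm}

\subsection{Context}
For $H=0$, Gr\"uter and Jost \cite{GJ1} found an embedded free boundary disk in every convex body; see \cite{SSWZ} for recent progress. For $H\neq0$, two sheets with opposite normals can touch without violating the maximum principle, and the existing theories control either the topology or the self-intersections.

The mapping approach \cite{St88,Ch22,Ch23}, recently extended to arbitrary codimension by Gao and Zhu \cite{GZ}, gives branched disks. Minimizing area under a volume constraint gives finite systems of branched disks \cite{BK}. The min-max theory of Li, Zhou and Zhu \cite{LZZ} gives almost embedded surfaces of uncontrolled topology. To our knowledge, embedded disks with $H\ne0$ on a general convex surface were available only by perturbation, either from minimal disks or, for large $H$, from hemispheres \cite{Fall}. Those methods give no range of $H$ that is uniform in $K$. For the Plateau problem, Rellich's conjecture was proved in \cite{BC84,St86}.

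Ros and Vergasta \cite{RV} showed that stable free boundary surfaces in strictly convex bodies have one of finitely many topological types, and Nunes \cite{Nu} shortened their list. We know of no earlier example other than a disk. Theorem~\ref{thm:annulus} does not contradict the conjecture that \emph{isoperimetric} surfaces in such bodies are disks (see \cite{Ros}). It shows that any proof of that conjecture must use more than stability.

\subsection{Outline}
We change the variational problem of \cite{St88,Ch23} in two ways. The boundary of the disk is allowed to move in the solid body $K$, and volume is counted only outside $K$. The first change makes the constraint convex, as in the Signorini problem, and forces the disk to leave $\Sigma$ on the outer side. The second makes the volume single-valued. Palais--Smale sequences are then bounded, so no value of $H$ has to be discarded. A perturbation in the manner of Sacks and Uhlenbeck \cite{SU} produces a solution whose free energy is below that of a round sphere, the threshold familiar from \cite{BC84}.

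The price is that this solution may dip into $K$, where it would be minimal. We exclude this, together with branch points and self-intersections, by proving that each of them costs at least the free energy of a round sphere. The proof combines Minkowski's formula with the monotonicity identity behind the Li--Yau inequality \cite{LY,Si}.

For a double point outside $K$, the boundary term in that identity has the wrong sign. We correct it with a solution of the eikonal equation that acts as the distance to a mirror image of the point. Mirror images in monotonicity formulas go back to \cite{GJ2}; see also \cite{Vo}. Sharp curvature inequalities outside convex sets appear in \cite{CGR}.

\subsection{Organization}
Section~\ref{sec:functional} introduces the perturbed functional. Section~\ref{sec:estimates} contains the estimates on its critical points and describes their limits. The density bounds are proved in Section~\ref{sec:density}. Critical points are constructed in Section~\ref{sec:existence}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:annulus} proves Theorem~\ref{thm:annulus} and is independent of the rest.

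\section{The perturbed functional}\label{sec:functional}

\subsection{Notation}
Until the end of Section~\ref{sec:proof} we assume, after a dilation and a translation, that
\[
H=2,\qquad \diam K\le\tfrac12,\qquad 0\in\operatorname{int}K .
\]
Then there are $\rho_0<\rho_1<\frac12$ with $K\subset B_{\rho_0}(0)$. We write $Ju=u_{x^1}\times u_{x^2}$, so that $|Ju|\le\frac12|\nabla u|^2$. Balls in $\RR^3$ are denoted by $B_r$ and disks in $\RR^2$ by $\bB_r$. Constants $C$ may depend on $K$, but not on the index $j$ introduced next.

Fix $\ep_j\downarrow0$, and smooth functions $f_j:\RR^3\to[0,2]$ that vanish near $K$ and equal $2$ at distance at least $\ep_j$ from $K$. We may assume $f_j=2$ outside $B_{\rho_0}(0)$. Let $f_\infty$ be $0$ on $K$ and $2$ elsewhere. For $p\in K$ and $j\le\infty$ set
\[
Q_{j,p}(y)=(y-p)\int_0^1f_j\big(p+t(y-p)\big)\,t^2\,dt,\qquad Q_j=Q_{j,0}.
\]
For finite $j$, this field has divergence $f_j$ and vanishes on a convex neighborhood of $K$. Moreover $Q_{j,p}\to Q_{\infty,p}$ pointwise, and $Q_j\to Q_\infty$ uniformly. If $\ell$ is the length of $[p,y]\cap K$, then
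\begin{equation}\label{eq:Qinfty}
Q_{\infty,p}(y)=\frac23\Big(1-\frac{\ell^3}{|y-p|^3}\Big)(y-p).
\end{equation}

Choose a smooth function $\chi$ with $\chi=0$ on $[0,\rho_0]$, $0\le\chi'\le1$, and $\chi(r)=r-\rho_1$ for large $r$. Put $X(y)=-\frac13\chi(|y|)\,y/|y|$. Then $X=0$ near $K$ and $f_jX=2X$. The matrix $DX$ is symmetric, with eigenvalues in $[-\frac13,0]$. Define
\[
e_j(u)=\tfrac12|\nabla u|^2+\sum_\alpha DX(u)u_{x^\alpha}\cdot u_{x^\alpha}+(Q_j+2X)(u)\cdot Ju .
\]

\begin{lemm}\label{lem:e}
With $c_0=\frac16-\frac{\rho_1}3>0$, we have $e_j(u)\ge c_0|\nabla u|^2$ for all $j\le\infty$.
\end{lemm}
\begin{proof}
The field $Q_j$ is radial, and at radius $r$ its length lies between $\frac23(r-\rho_0)_+$ and $\frac23r$. Since $r-\rho_1\le\chi(r)\le(r-\rho_0)_+$, we get $|Q_j+2X|\le\frac23\rho_1$. The claim follows from $DX\ge-\frac13$.
\end{proof}

\subsection{Definition of the functional}
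On the closed convex set
\[
\cC=\{u\in W^{1,4}(\bB;\RR^3):u(\partial\bB)\subset K\}
\]
we consider
\[
E_j(u)=\int_\bB\Big(\frac12|\nabla u|^2+Q_j(u)\cdot Ju\Big)+\frac{\ep_j}2\|\nabla u\|_4^2 .
\]
This functional is $C^1$ on $W^{1,4}$. If $u\in\cC$ is non-constant, then $Q_j(u)$ vanishes near $\partial\bB$, and integration by parts gives
\begin{equation}\label{eq:firstvar}
E_j'(u)\varphi=\int_\bB a\,\nabla u\cdot\nabla\varphi+g\cdot\varphi,
\end{equation}
where
\[
a=1+\mu|\nabla u|^2,\qquad\mu=\ep_j\|\nabla u\|_4^{-2},\qquad g=f_j(u)Ju,\qquad |g|\le|\nabla u|^2 .
\]
We call $u\in\cC$ a \emph{critical point} if $E_j'(u)(w-u)\ge0$ for all $w\in\cC$. Taking $\varphi=X(u)$ in \eqref{eq:firstvar}, we find
\begin{equation}\label{eq:AR}
E_j(u)+E_j'(u)X(u)\ \ge\ \int_\bB e_j(u)+\frac{\ep_j}6\|\nabla u\|_4^2\qquad\text{for all }u\in\cC .
\end{equation}

\subsection{The Palais--Smale condition}
\begin{prop}\label{prop:PS}
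Fix $j$. Let $u_n\in\cC$ have $E_j(u_n)$ bounded, and suppose that
\[
E_j'(u_n)(w-u_n)\ge-\delta_n\|w-u_n\|_{1,4}\quad\text{for all }w\in\cC,
\]
where $\delta_n\to0$. Then a subsequence converges in $W^{1,4}$ to a critical point.
\end{prop}
\begin{proof}
Both maps $u_n\pm X(u_n)$ belong to $\cC$, and $\|X(u_n)\|_{1,4}\le C\|u_n\|_{1,4}\le C(1+\|\nabla u_n\|_4)$. By \eqref{eq:AR} and Lemma~\ref{lem:e}, the sequence is bounded. So a subsequence converges weakly and uniformly to some $u\in\cC$.

Let $F(u)=\frac12\|\nabla u\|_2^2+\frac{\ep_j}2\|\nabla u\|_4^2$. The choice $w=u$ gives $F'(u_n)(u-u_n)\ge-o(1)$, and then convexity gives $F(u)\ge\limsup F(u_n)$. Hence $\|\nabla u_n\|_4\to\|\nabla u\|_4$, and the convergence is strong.
\end{proof}

\section{Main estimates}\label{sec:estimates}

\subsection{Bounds on critical points}
In this subsection $u$ is a non-constant critical point of $E_j$, and $a,\mu,g$ are as in \eqref{eq:firstvar}. We regard $\mu$ and $g\in L^2$ as fixed. By convexity, $u$ then minimizes
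\begin{equation}\label{eq:frozen}
w\longmapsto\int_\bB\frac12|\nabla w|^2+\frac\mu4|\nabla w|^4+g\cdot w
\end{equation}
over $\cC$. Taking for $w$ a constant equal to a boundary value of $u$ in the definition of a critical point, we get $\int a|\nabla u|^2\le\osc u\cdot\int|\nabla u|^2$. Hence
\begin{equation}\label{eq:osc}
\osc_\bB u\ge1 .
\end{equation}

\begin{prop}\label{prop:reg}
We have $u\in W^{2,2}(\bB)$, and almost everywhere on $\partial\bB$,
\begin{equation}\label{eq:signorini}
u_r\cdot(y-u)\ge0\qquad\text{for all }y\in K.
\end{equation}
There is a universal $\eta_0>0$ such that, if $\rho\le\frac18$ and $\int_{\bB_\rho(x_0)\cap\bB}|\nabla u|^2\le\eta_0$, then
\begin{equation}\label{eq:epsreg}
\rho^2\int_{\bB_{\rho/2}(x_0)\cap\bB}|\nabla^2u|^2\le C\int_{\bB_\rho(x_0)\cap\bB}a|\nabla u|^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $0\le\zeta\le1$ be a cutoff function supported in a disk of radius at most $\frac18$. We first show that
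\begin{equation}\label{eq:H2}
\int_\bB\zeta^2|\nabla^2u|^2\le C\int_\bB\zeta^2|g|^2+C\int_\bB(\zeta^2+|\nabla\zeta|^2)\,a|\nabla u|^2 .
\end{equation}
Suppose that $\zeta$ is supported in $\{|x|>\frac12\}$. For a function $\psi$ write $\psi^t(x)=\psi(e^{it}x)$, and put $\omega=u^t-u$. The map $u^t$ minimizes \eqref{eq:frozen} with $g^t$ in place of $g$. Since $K$ is convex, $u+\zeta^2\omega$ and $u^t-\zeta^2\omega$ lie in $\cC$. Adding the two variational inequalities gives
\[
\int_\bB\big(\mathcal A(\nabla u^t)-\mathcal A(\nabla u)\big)\cdot\nabla(\zeta^2\omega)\le\int_\bB g\cdot\big(\zeta^2\omega-(\zeta^2\omega)^{-t}\big),
\]
where $\mathcal A(\xi)=(1+\mu|\xi|^2)\xi$.

Let $\bar a=1+\mu(|\nabla u|^2+|\nabla u^t|^2)$. The difference $\mathcal A(\nabla u^t)-\mathcal A(\nabla u)$ has norm at most $C\bar a|\nabla\omega|$, and its product with $\nabla\omega$ is at least $C^{-1}\bar a|\nabla\omega|^2$. The right hand side above is at most
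\[
|t|\sup_{|s|\le|t|}\|\zeta g^s\|_2\,\big(\|\zeta\nabla\omega\|_2+2\|\,|\nabla\zeta|\,\omega\|_2\big).
\]
We apply Young's inequality, divide by $t^2$, and let $t\to0$. Since $\omega/t\to u_\theta$ in $L^4$, this bounds $\int\zeta^2|\nabla u_\theta|^2$ by the right hand side of \eqref{eq:H2}.

If $\zeta$ has compact support in $\bB$, the same argument with translations proves \eqref{eq:H2} itself. In particular $u\in W^{2,2}_{\rm loc}(\bB)$, and almost everywhere
\[
\Delta u+\frac{2\mu}a\sum_{\alpha,\beta}(u_{x^\beta}\cdot u_{x^\alpha x^\beta})\,u_{x^\alpha}=\frac ga .
\]
The coefficients here are bounded, and the coefficient of $u_{rr}$ is the matrix $\mathrm{Id}+\frac{2\mu}au_r\otimes u_r\ge\mathrm{Id}$. Hence $|\nabla^2u|\le C(|\nabla u_\theta|+|\nabla u|+|g|)$ on $\{|x|>\frac12\}$, and \eqref{eq:H2} follows in all cases.

Thus $u\in W^{2,2}(\bB)$. Testing with $w=u+\zeta(y-u)$ and integrating by parts gives \eqref{eq:signorini}.

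Finally, suppose that $\zeta$ is supported where the Dirichlet integral is at most $\eta_0$. The embedding $W^{1,1}\subset L^2$, applied to $\zeta|\nabla u|^2$, gives
\[
\int\zeta^2|g|^2\le\int\zeta^2|\nabla u|^4\le C\eta_0\int\zeta^2|\nabla^2u|^2+C\eta_0\int(\zeta^2+|\nabla\zeta|^2)|\nabla u|^2 .
\]
For small $\eta_0$ the first term is absorbed in \eqref{eq:H2}, and \eqref{eq:epsreg} follows.
\end{proof}

The next lemma shows that the perturbation does not survive in a bubble. Pohozaev identities are used for the same purpose in \cite{La,Ch23}.

\begin{lemm}\label{lem:poh}
For all $x_0\in\overline\bB$ and all sufficiently small $\rho$,
\[
\mu\int_{\bB_\rho(x_0)\cap\bB}|\nabla u|^4\le\frac C{|\log\rho|}\int_\bB a|\nabla u|^2 .
\]
\end{lemm}
\begin{proof}
Compose $u$ with the flow of a vector field $Y$ tangent to $\partial\bB$. Since $u$ minimizes \eqref{eq:frozen} and $g\cdot u_{x^\alpha}=0$, we obtain $\int T_{\alpha\beta}\,\partial_\alpha Y^\beta=0$, where
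\[
T_{\alpha\beta}=a\,u_{x^\alpha}\cdot u_{x^\beta}-\Big(\frac12|\nabla u|^2+\frac\mu4|\nabla u|^4\Big)\delta_{\alpha\beta}.
\]
This tensor is symmetric, with $\tr T=\frac\mu2|\nabla u|^4$ and $|T|\le Ca|\nabla u|^2$.

Let $\zeta$ be the logarithmic cutoff that equals $1$ on $\bB_\rho(x_0)$ and vanishes outside $\bB_{\sqrt\rho}(x_0)$. It satisfies $|x-x_0||\nabla\zeta|\le2/|\log\rho|$. In complex notation, take
\[
Y=\zeta\,(x-x_0)\ \text{ if }\bB_{\sqrt\rho}(x_0)\subset\bB,\qquad Y=\zeta\,\frac{x^2-x_0^2}{2x_0}\ \text{ if }x_0\in\partial\bB .
\]
In both cases $Y/\zeta$ is holomorphic and vanishes at $x_0$, and its derivative has real part at least $\frac12$ on the support of $\zeta$. This gives the estimate in these two cases. In the remaining case, $\bB_\rho(x_0)$ lies in a disk of radius $2\sqrt\rho$ centered on $\partial\bB$.
\end{proof}

\subsection{Limit maps}
Let $S$ be one of $\bB$, $\RR^2_+$, $\RR^2$, and let $\eta$ be the outward normal of $\partial S$.

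\begin{defi}\label{def:limit}
A \emph{limit map} is a non-constant map $v:\overline S\to\RR^3$, of class $W^{2,2}$ on bounded subsets of $S$ and with finite Dirichlet integral, such that:
\begin{enumerate}
\item[(i)] $\Delta v=h\,Jv$, where $h:S\to[0,2]$ is measurable and $h=2$ on $\{v\notin K\}$;
\item[(ii)] $v(\partial S)\subset K$, and almost everywhere on $\partial S$ we have $v_\eta\cdot(y-v)\ge0$ for all $y\in K$.
\end{enumerate}
Its \emph{free energy} is $\Phi(v)=\int_S\frac12|\nabla v|^2+Q_\infty(v)\cdot Jv$.
\end{defi}

A limit map is $C^{1,\alpha}$ in $S$. For such a map we write $dA=\frac12|\nabla v|^2dx$ and $n=Jv/|Jv|$. For $p\in\RR^3$ we set
\[
\Theta(p)=\liminf_{\sigma\to0}\frac1{\pi\sigma^2}\int_{\{|v-p|<\sigma\}}dA .
\]
For a vector field $Z$ on $\RR^3$, we write $\Div_vZ=\Div Z-n\cdot DZ\,n$ for its divergence along the tangent plane.

\begin{lemm}\label{lem:limit}
Every limit map $v$ is weakly conformal and bounded. A point of $S$ of branching order $k\ge0$ contributes at least $k+1$ to $\Theta$ at its image. Moreover:
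\begin{enumerate}
\item[(a)] If $Z$ is a smooth vector field such that $Z(v)\cdot v_\eta$ has a fixed sign, or if $S=\bB$, then
\begin{equation}\label{eq:div}
\int_S(\Div_vZ+hZ\cdot n)\,dA=\int_{\partial S}Z(v)\cdot v_\eta .
\end{equation}
\item[(b)] $\Phi(v)=\int_Se_\infty(v)$, and $\Phi(v)=\int_S(1+Q_{\infty,p}\cdot n)\,dA$ for every $p\in K$.
\end{enumerate}
\end{lemm}
\begin{proof}
For almost every $x_0\in\partial S$, the function $x\mapsto v_\eta(x_0)\cdot v(x)$ on $\partial S$ is differentiable at $x_0$, and by (ii) it has a minimum there. So the normal and tangential derivatives of $v$ are orthogonal on $\partial S$. By (i), the Hopf differential is holomorphic. It is also integrable and real on $\partial S$, so it vanishes. The statement about $\Theta$ follows from the Hartman--Wintner expansion \cite{HW}.

To see that $v$ is bounded when $S\neq\bB$, use the Courant--Lebesgue lemma to find arbitrarily large $L$ such that $v(S\cap\partial\bB_L)$ has length at most $1$. With $G=S\cap\bB_L$, the set $v(\partial G)$ then lies in a ball of radius $2$. By the monotonicity formula for mean curvature at most $2$, each unit ball that is centered on $v(G)$ and misses $v(\partial G)$ contains area at least $\pi e^{-2}$. Since $v(G)$ is connected and the total area is finite, $\diam v(G)$ is bounded independently of $L$.

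For (a), multiply (i) by $\zeta_kZ(v)$ and integrate by parts. Here $\zeta_k\uparrow1$ are logarithmic cutoffs with $\|\nabla\zeta_k\|_2\to0$. The first identity in (b) is \eqref{eq:div} with $Z=X$.

For the second identity, note that $Y=Q_{j,p}-Q_j$ is smooth and divergence-free, and vanishes on a convex neighborhood of $K$. Hence $Y=\operatorname{curl}P$, where $P(y)=\int_0^1t\,Y(ty)\times y\,dt$ vanishes near $K$. Stokes' theorem, with the same cutoffs, gives $\int Y(v)\cdot Jv=0$. Now let $j\to\infty$.
\end{proof}

\section{Density estimates}\label{sec:density}

Let $v$ be a limit map. For $p\in\RR^3$ put
\[
r=|v-p|,\qquad z=\frac{(v-p)\cdot n}{r^2}.
\]
Apply \eqref{eq:div} to the field $Z(y)=(y-p)/\max\{|y-p|,\sigma\}^2$. This is allowed for almost every $\sigma$, by approximation. We have $\Div_vZ=2z^2$ where $r>\sigma$, and $\Div_vZ=2\sigma^{-2}$ where $r<\sigma$. Letting $\sigma\to0$ gives
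\begin{equation}\label{eq:LY}
2\pi\Theta(p)+\int_S(2z^2+hz)\,dA\le\int_{\partial S}\frac{(v-p)\cdot v_\eta}{r^2}.
\end{equation}
We use this in two situations. If $p\in K$, the boundary integrand is non-positive by (ii). If $p\notin K$ and $S=\bB$, then $r$ is bounded below on $\partial S$.

\subsection{Points of $K$}
\begin{prop}\label{prop:inK}
If $v$ is a limit map and $p\in K$, then $\Phi(v)\ge\frac{4\pi}3\,\Theta(p)$.
\end{prop}
\begin{proof}
Let $s=-(v-p)\cdot v_\eta\ge0$ on $\partial S$. With $Z=y-p$, formula \eqref{eq:div} reads
\[
\int_S(2+hr^2z)\,dA=-\int_{\partial S}s .
\]
By \eqref{eq:Qinfty}, we have $3Q_{\infty,p}(v)-h(v-p)=-b\,(v-p)$, where $b=h$ on $\{v\in K\}$ and $b=2\ell^3/r^3$ elsewhere. In both cases $0\le br^2\le2(\diam K)^2\le\frac12$. Lemma~\ref{lem:limit}(b) now gives
\[
3\Phi(v)=\int_S(1-br^2z)\,dA-\int_{\partial S}s .
\]
Combining this with twice \eqref{eq:LY}, we obtain
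\[
3\Phi(v)\ge4\pi\Theta(p)+\int_S\big[1+4z^2+(2h-br^2)z\big]dA+\int_{\partial S}\Big(\frac2{r^2}-1\Big)s .
\]
The first integrand is non-negative because $|2h-br^2|\le4$. The second is non-negative because $r\le\frac12$ on $\partial S$.
\end{proof}

\subsection{Points outside $K$}
Let $U$ be the closure of $\RR^3\setminus K$. Fix $q\in\Sigma$ and $\tau>0$, and define
\[
G(y)=\sqrt{|y-q|^2+\tau^2}\quad(y\in K),\qquad s(y)=(y-q)\cdot\bN(y)\ge0\quad(y\in\Sigma),
\]
\[
d(x)=\min_{y\in K}\big(|x-y|+G(y)\big)\quad(x\in U).
\]
If $K$ were a half-space, $d$ would be the distance to the mirror image of $q+\tau\bN(q)$.

\begin{lemm}\label{lem:mirror}
The function $d$ is smooth on $U$. With $\xi=\nabla d$, we have $|\xi|=1$ and
\[
\nabla^2d\ge\frac{\mathrm{Id}-\xi\otimes\xi}d\ \text{ on }U,\qquad d=G\ \text{ and }\ \xi\cdot\bN=\frac{\sqrt{s^2+\tau^2}}G\ \text{ on }\Sigma .
\]
Moreover, there is a smooth function $\phi\ge0$ on $U$ such that
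\[
\Div(\phi\xi)=0\ \text{ on }U,\qquad\phi\,\xi\cdot\bN=2s\ \text{ on }\Sigma,\qquad\phi\,d\le2\max_\Sigma G^2 .
\]
\end{lemm}
\begin{proof}
For $y\in\Sigma$ let $\beta=\sqrt{s(y)^2+\tau^2}-s(y)>0$ and $p_y=q-\beta\bN(y)$. Every $y'\in K$ satisfies $(y'-q)\cdot\bN(y)\le s(y)$. Hence
\[
|y'-p_y|^2\le|y'-q|^2+2\beta s(y)+\beta^2=G(y')^2 ,
\]
with equality at $y'=y$. By the triangle inequality, $d\ge|\cdot-p_y|$ on $U$. Equality holds on the ray that starts at $y$ in the direction $\xi_y=(y-p_y)/G(y)$, and $y$ is the minimizer for the points of this ray. The unit vector $\xi_y$ has the same tangential part as $\nabla G(y)$, and its normal component is $\sqrt{s^2+\tau^2}/G>0$.

Conversely, let $x\notin K$. The function $|x-\cdot|+G$ has positive definite Hessian on $K$, so its minimizer $y$ is unique. Since $|\nabla G|<1$, the point $y$ lies on $\Sigma$, and
\[
\frac{x-y}{|x-y|}=\nabla G(y)+\lambda\bN(y)\qquad\text{for some }\lambda\ge0 .
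\]
The left hand side is therefore $\xi_y$. Because $\Sigma$ is convex and $\lambda\ge0$, the point $y$ is a non-degenerate minimum of the restriction to $\Sigma$. So $y$ depends smoothly on $x$.

The rays are transverse to $\Sigma$, and it follows that $(y,t)\mapsto y+t\xi_y$ is a diffeomorphism from $\Sigma\times[0,\infty)$ onto $U$. In these coordinates $d=G(y)+t$. Along each ray, $d$ is touched from below by $|\cdot-p_y|$. This gives $\nabla d=\xi_y$ and the Hessian bound.

Define $\phi$ by solving the linear equation $\xi\cdot\nabla\phi+\phi\,\Delta d=0$ along the rays, with initial value $2sG/\sqrt{s^2+\tau^2}\le2G$. Since $\Delta d\ge2/d$, the function $\phi d^2$ is non-increasing along each ray. Hence $\phi d\le2G(y)^3/d\le2G(y)^2$.
\end{proof}

\begin{prop}\label{prop:outK}
Let $v:\overline\bB\to U$ be a smooth limit map with $h\equiv2$. Then $\Phi(v)\ge\frac{2\pi}3\,\Theta(p)$ for every $p\notin K$.
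\end{prop}
\begin{proof}
Let $q$ be the point of $K$ nearest to $p$, and let $t=|p-q|$. We apply Lemma~\ref{lem:mirror} with
\[
\tau=t\ \text{ if }t\le\tfrac{\sqrt3}2,\qquad\tau=\tfrac12\ \text{ otherwise}.
\]
Then $G\le1$ on $K$, so $0\le\phi d\le2$. Put $\tilde z=\xi\cdot n/d$. Along the boundary we have $v(\partial\bB)\subset\Sigma$, and by (ii) the outward conormal is $-\bN$. Boundary integrals in this proof are taken with respect to arc length on the image.

\emph{Step 1: the free energy.} The fields $Q_\infty$ and $\frac13\big(2(y-q)-\phi\xi\big)$ are smooth on $U$, have divergence $2$, and have zero normal component on $\Sigma$. Since $H_2(U,\Sigma)=0$, they have the same flux through $v$. Formula \eqref{eq:div} with $Z=y-q$ gives $\int(2+2(v-q)\cdot n)\,dA=-\int_{\partial\bB}s$. Therefore
\begin{equation}\label{eq:A}
3\Phi(v)=\int_\bB(1-\phi d\,\tilde z)\,dA-\int_{\partial\bB}s .
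\end{equation}

\emph{Step 2: two monotonicity inequalities.} The Hessian bound implies $\Div_v(\xi/d)\ge2\tilde z^2$. So \eqref{eq:div} with $Z=\xi/d$ yields
\begin{equation}\label{eq:B}
\int_\bB(2\tilde z^2+2\tilde z)\,dA+\int_{\partial\bB}\frac{\sqrt{s^2+\tau^2}}{G^2}\le0 .
\end{equation}
For $y\in\Sigma$ write $\rho=|y-q|\le\frac12$. Then $(y-p)\cdot\bN\ge s-t$, and $|y-p|^2\ge\rho^2+t^2$ by convexity. So \eqref{eq:LY} yields
\begin{equation}\label{eq:C}
2\pi\Theta(p)+\int_\bB(2z^2+2z)\,dA-\int_{\partial\bB}\frac{(t-s)_+}{\rho^2+t^2}\le0 .
\end{equation}
Combining \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C}, we obtain
\begin{align*}
3\Phi(v)\ge2\pi\Theta(p)&+\int_\bB\Big[2\big(z+\tfrac12\big)^2+2\big(\tilde z+\tfrac12\big)^2-\phi d\,\tilde z\Big]dA\\
&+\int_{\partial\bB}\Big[\frac{\sqrt{s^2+\tau^2}}{\rho^2+\tau^2}-\frac{(t-s)_+}{\rho^2+t^2}-s\Big].
\end{align*}

\emph{Step 3: signs.} The first integrand is non-negative, since $2(\tilde z+\frac12)^2\ge4\tilde z_+$ and $0\le\phi d\le2$.

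If $t\le\frac{\sqrt3}2$, the second integrand is non-negative because $\sqrt{s^2+t^2}-(t-s)_+\ge s$ and $\rho^2+t^2\le1$.

If $t>\frac{\sqrt3}2$, then $\rho\le\frac12$ implies
\[
\frac t{\rho^2+t^2}\le\frac{\sqrt3/2}{\rho^2+\frac34}\le\frac{\sqrt3/4}{\rho^2+\frac14},\qquad s\le\frac{s/2}{\rho^2+\frac14}.
\]
By the Cauchy--Schwarz inequality, $\frac s2+\frac{\sqrt3}4\le\sqrt{s^2+\frac14}$. So the second integrand is non-negative in this case too.
\end{proof}

\section{Existence of critical points}\label{sec:existence}

We use the mountain pass theorem on a closed convex set $\cC$, in the following form (see \cite{Sz} and \cite[Chapter II]{StB}). Let $E$ be a $C^1$ functional with the compactness property of Proposition~\ref{prop:PS}. Let $c$ be the infimum of $\max E\circ\gamma$ over the paths $\gamma$ in $\cC$ that join two given points. If $c$ exceeds the values of $E$ at both points, then $c$ is a critical value.

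\begin{prop}\label{prop:exist}
There is a constant $c_*<\frac{4\pi}3$ such that, for all large $j$, the functional $E_j$ has a non-constant critical point $u_j$ with
\begin{equation}\label{eq:level}
\int_\bB e_j(u_j)+\frac{\ep_j}6\|\nabla u_j\|_4^2\le c_* .
\end{equation}
\end{prop}
\begin{proof}
By the Sobolev inequality, there is $\beta>0$ such that $|Q_j(u)|\le\frac23|u|\le1$ whenever $u\in\cC$ and $\|\nabla u\|_4\le\beta$. For such $u$ we have $E_j(u)\ge\frac{\ep_j}2\|\nabla u\|_4^2$. So every path from a constant map to a map of negative energy reaches the level $\frac{\ep_j}2\beta^2>0$.

We now construct such a path. Let $q$ be a point of $K$ farthest from the origin, and let $e=q/|q|$. Since $\Sigma$ is smooth, $K$ contains a closed ball $\overline{B_R(q-Re)}$. Put $\kappa=R/(4R+8)$. For small $\delta\in(0,R)$, let
\[
D=\{y\in\partial B_1(e):y\cdot e\le\kappa\delta\}.
\]
This cap has area $2\pi\kappa\delta$. For $y\in D$ and $0\le t\le2$, we have $|y|^2=2y\cdot e$, and hence
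\[
|(R-\delta)e+ty|^2\le R^2-R\delta+(4R+8)\kappa\delta=R^2 .
\]
Thus $q-\delta e+tD\subset K$.

Let $V$ be a conformal diffeomorphism from $\overline\bB$ onto the closure of $\partial B_1(e)\setminus D$, with $JV$ pointing inward. Then $\gamma(t)=q-\delta e+tV$, for $0\le t\le2$, is a path in $\cC$ that starts at a constant map. Since $Q_j=0$ on $K$, the divergence theorem gives
\[
E_j(\gamma(t))=(4\pi-2\pi\kappa\delta)t^2-\int_{B_t(q-\delta e+te)}f_j+\frac{\ep_j}2t^2\|\nabla V\|_4^2 .
\]
The ball in this formula lies in $\{y\cdot e\ge|q|-\delta\}$, and $f_j=2$ outside $B_{|q|+\ep_j}(0)$. Hence
\[
E_j(\gamma(t))\le4\pi t^2-\frac{8\pi}3t^3-2\pi\kappa\delta t^2+C(\delta+\ep_j)^2+2\ep_j\|\nabla V\|_4^2 .
\]
The function $4\pi t^2-\frac{8\pi}3t^3$ is at most $\frac{4\pi}3$. It is at most $\frac{2\pi}3$ for $t\le\frac12$, and it is negative at $t=2$. Fix $\delta$ small. Then for large $j$ we have $E_j(\gamma(2))<0$ and $\max_tE_j(\gamma(t))\le c_*$, where $c_*<\frac{4\pi}3$ is independent of $j$.

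The mountain pass theorem gives a critical point $u_j$ with $0<E_j(u_j)\le c_*$. In particular $u_j$ is not constant. Since $u_j\pm X(u_j)\in\cC$, we have $E_j'(u_j)X(u_j)=0$, and \eqref{eq:level} follows from \eqref{eq:AR}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We need three regularity facts about non-constant solutions of \eqref{eq:bvp}. They are the case $\tau=0$ of results in \cite[Sections 2.3, 3.2 and 3.3]{Ch23}.
\begin{enumerate}
\item[(R1)] A weak solution that is of class $W^{1,q}$ locally up to the boundary, for some $q>2$, is smooth up to the boundary.
\item[(R2)] A bounded smooth solution on $\overline{\RR^2_+}$ with finite Dirichlet integral becomes smooth on $\overline\bB$ after a conformal change of variables.
\item[(R3)] At each point $x_0\in\overline\bB$, a smooth solution satisfies $\partial u=(x-x_0)^k(w+o(1))$ in complex notation, for some integer $k\ge0$ and some $w\ne0$.
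\end{enumerate}

\begin{prop}\label{prop:limit}
There is a limit map $v$ on $S=\bB$ or $S=\RR^2_+$ with $\Phi(v)<\frac{4\pi}3$.
\end{prop}
\begin{proof}
Let $u_j$ be given by Proposition~\ref{prop:exist}, and let $a_j,\mu_j$ be as in \eqref{eq:firstvar}. By \eqref{eq:level} and Lemma~\ref{lem:e},
\[
\int a_j|\nabla u_j|^2=\|\nabla u_j\|_2^2+\ep_j\|\nabla u_j\|_4^2\le C .
\]
Let $r_j$ be the largest number in $(0,\frac18]$ such that $\int_{\bB_{r_j}(x)\cap\bB}|\nabla u_j|^2\le\eta_0$ for all $x\in\overline\bB$. We pass to subsequences without comment.

\emph{Case 1: $\inf r_j>0$.} Put $S=\bB$ and $v_j=u_j$. By \eqref{eq:epsreg}, these maps are bounded in $W^{2,2}$. By \eqref{eq:osc}, their limit is non-constant and $\mu_j\to0$.

\emph{Case 2: $r_j\to0$.} Choose $x_j$ with $\int_{\bB_{r_j}(x_j)\cap\bB}|\nabla u_j|^2=\eta_0$. H\"older's inequality and Lemma~\ref{lem:poh} give
\[
\frac{\mu_j}{r_j^2}\cdot\frac{\eta_0^2}\pi\le\mu_j\int_{\bB_{r_j}(x_j)\cap\bB}|\nabla u_j|^4\longrightarrow0 .
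\]
If $(1-|x_j|)/r_j\to\infty$, put $S=\RR^2$ and $v_j(x)=u_j(x_j+r_jx)$. Otherwise put $S=\RR^2_+$ and
\[
v_j(x)=u_j\Big(\frac{x_j}{|x_j|}\cdot\frac{2i-r_jx}{2i+r_jx}\Big).
\]
By \eqref{eq:epsreg}, the gradients $\nabla v_j$ are bounded in $W^{1,2}$ on bounded sets. A fixed bounded set carries Dirichlet integral at least $\eta_0$ for every $j$.

\emph{Passage to the limit.} Suppose that $v_j(0)$ is bounded, which is automatic when $S\ne\RR^2$. Then in both cases $v_j$ converges to a non-constant map $v$. On bounded sets the convergence is weak in $W^{2,2}$, uniform, and strong in $W^{1,q}$ for all $q<\infty$. The rescaled coefficients $a_j$ tend to $1$ in every $L^q_{\rm loc}$.

Let $h$ be a weak-$*$ limit of $f_j(v_j)$. Then (i) of Definition~\ref{def:limit} holds. Condition (ii) follows from \eqref{eq:signorini} and the compactness of traces. So $v$ is a limit map. The integral of $e_j$ is conformally invariant and $e_j\ge0$. Hence Fatou's lemma, \eqref{eq:level} and Lemma~\ref{lem:limit}(b) give
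\[
\Phi(v)=\int_Se_\infty(v)\le c_*<\frac{4\pi}3 .
\]

\emph{Exclusion of $S=\RR^2$.} Suppose first that $v_j(0)$ is bounded. If the image of $v$ meets $K$, then Proposition~\ref{prop:inK} gives $\Phi(v)\ge\frac{4\pi}3$, a contradiction. Otherwise $h\equiv2$. By \cite[Lemma A.1]{BC85}, $v$ is then a branched covering, of some degree $k\ge1$, of the boundary of a unit ball $B$, with $Jv$ pointing inward. This gives
\[
\Phi(v)=k\big(4\pi-2|B\setminus K|\big)\ge\frac{4\pi}3,
\]
again a contradiction.

Finally, suppose that $|v_j(0)|\to\infty$. Then $v_j-v_j(0)$ converges to such a covering $v$. Locally uniformly, $DX(v_j)\to-\frac13\mathrm{Id}$, and $(Q_j+2X)(v_j)$ tends to a constant vector. Since $\int Jv=0$, Fatou's lemma gives $c_*\ge\frac16\int|\nabla v|^2=\frac{4\pi k}3$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v$ be given by Proposition~\ref{prop:limit}. By Proposition~\ref{prop:inK},
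\begin{equation}\label{eq:theta1}
\Theta(p)<1\qquad\text{for all }p\in K .
\end{equation}
An interior point of $S$ contributes at least $1$ to the density at its image. Hence $v(S)\cap K=\emptyset$. It follows that $h\equiv2$, and by continuity $v(\partial S)\subset\Sigma$. Condition (ii) now implies that $v_\eta$ is normal to $\Sigma$.

So $v$ is a weak solution of the free boundary problem. By (R1) and (R2), a conformal reparametrization $u$ of $v$ is a smooth solution of \eqref{eq:bvp} on $\overline\bB$. It is a limit map with the same $\Phi$ and $\Theta$ as $v$.

By (R3), a point of $\partial\bB$ of branching order $k$ contributes $(k+1)/2$ to the density at its image. So \eqref{eq:theta1} shows that $u$ has no branch points on $\partial\bB$ and is injective there.

By Proposition~\ref{prop:outK}, we have $\Theta(p)<2$ for all $p\notin K$. So $u$ has no branch points in $\bB$ and is injective there. Since $u(\bB)$ and $u(\partial\bB)$ are disjoint, $u$ is an embedding.

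The disk separates $U$ into an unbounded component and a bounded one, which we call $W$. At the point of the disk farthest from the origin, the mean curvature vector $2n$ points into $W$. The divergence theorem then gives $\Phi(u)=\operatorname{Area}(u)-2|W|$. This is less than $\frac{4\pi}3$, and scaling back completes the proof.
\end{proof}

\section{A stable annulus}\label{sec:annulus}

A short circular cylinder between two parallel planes is stable \cite{Vog}, and horizontal translations are neutral directions. We replace the cylinder by a piece of an unduloid that extends beyond an inflection circle. One of the planes then becomes a convex cone, and the neutral directions become strictly stable.

\begin{proof}[Proof of Theorem~\ref{thm:annulus}]
\emph{Step 1: the surface.} Let $(r,y^3,\alpha)$ solve
\[
r'=\sin\alpha,\qquad(y^3)'=\cos\alpha,\qquad\alpha'=\frac{\cos\alpha}r-1,
\]
as functions of $\sigma$, with $r(0)=1-\ep$ and $y^3(0)=\alpha(0)=0$. Rotating the curve $(r,y^3)$ about the vertical axis gives a surface of constant mean curvature $1$, with unit normal $\nu=\cos\alpha\,e_r-\sin\alpha\,e_3$. In $C^1$ on bounded intervals,
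\[
r=1-\ep\cos\sigma+O(\ep^2),\qquad\alpha=\ep\sin\sigma+O(\ep^2).
\]
Let $\ell=\frac{3\pi}4$, and let $M_\delta$ be the annulus $-\delta\le\sigma\le\ell$. For small $\ep>0$ we have
\begin{equation}\label{eq:signs}
\alpha'(0)>0,\qquad\alpha(\ell)>0,\qquad\alpha'(\ell)<0 .
\end{equation}

\emph{Step 2: coercivity.} Let $I_0(\varphi)=\int_{M_0}|\nabla\varphi|^2-|A|^2\varphi^2$. We claim that, for small $\ep>0$, there is $c>0$ with
\begin{equation}\label{eq:coercive}
I_0(\varphi)\ge c\|\varphi\|_{1,2}^2\qquad\text{whenever }\int_{M_0}\varphi=0 .
\end{equation}
The form splits over Fourier modes in the rotation angle $\vartheta$, and the constraint involves only the mode $0$.

At $\ep=0$, the form on the mode $0$ is $2\pi\int_0^\ell(\varphi'^2-\varphi^2)$. It is coercive on functions of mean zero, because $(\pi/\ell)^2=\frac{16}9>1$. This remains true for small $\ep$.

For the other modes put $w=\cos\alpha>0$. The function $\nu\cdot e_1=w\cos\vartheta$ is a Jacobi field, so
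\[
(rw')'+r\big(|A|^2-r^{-2}\big)w=0 .
\]
For $\varphi=w\psi(\sigma)\cos k\vartheta$ with $k\ge1$, and likewise with $\sin k\vartheta$, integration by parts gives
\[
\frac1\pi I_0(\varphi)=\int_0^\ell\Big(\psi'^2+\frac{k^2-1}{r^2}\psi^2\Big)w^2r\,d\sigma+\Big[rww'\psi^2\Big]_0^\ell .
\]
Here $w'=-\alpha'\sin\alpha$ vanishes at $0$, and it is positive at $\ell$ by \eqref{eq:signs}. So the form is coercive on these modes, uniformly in $k$. This proves \eqref{eq:coercive}.

Fix such an $\ep$. After a linear reparametrization of $[-\delta,\ell]$, the form and the constraint depend continuously on $\delta$. So for small $\delta>0$, the form
\begin{equation}\label{eq:Idelta}
\int_{M_\delta}\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)-\delta\int_{\partial M_\delta}\varphi^2
\end{equation}
is positive definite on functions of mean zero.

\emph{Step 3: the convex body.} By \eqref{eq:signs}, the numbers $m_-=-\tan\alpha(-\delta)$ and $m_+=\tan\alpha(\ell)$ are positive and small. Let $r_-=r(-\delta)$ and $r_+=r(\ell)$. Choose smooth even functions $\phi_\pm:\RR\to\RR$ with $\phi_\pm''>0$ everywhere, $\phi_\pm'\le2m_\pm$ on $[0,2]$, and
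\[
\phi_-(r_-)=y^3(-\delta),\quad\phi_+(r_+)=-y^3(\ell),\quad\phi_\pm'(r_\pm)=m_\pm,\quad\phi_\pm''(r_\pm)\le\delta .
\]
The set $\{\phi_-(r)\le y^3\le-\phi_+(r)\}$ is compact and convex. Its boundary has positive Gauss curvature except along one circular edge, which lies in $\{r>2\}$. Rounding this edge, we obtain a smooth convex body $K$ whose boundary $\Sigma$ has positive Gauss curvature.

Along $\partial M_\delta$, the meridians of $\Sigma$ are tangent to $\nu$. So $M_\delta$ meets $\Sigma$ orthogonally, and $0<h^\Sigma(\nu,\nu)\le\delta$ there. The functions $y^3-\phi_-(r)$ and $y^3+\phi_+(r)$ are strictly increasing in $\sigma$, so $M_\delta$ is properly embedded in $K$.

The index form \eqref{eq:I} of $M_\delta$ dominates \eqref{eq:Idelta}. Hence $M_\delta$ is strictly stable. Since $I(1)<0$, its Morse index is exactly one.
\end{proof}

\end{document}
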